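\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Loewner's inequality fails in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loewner proved that among Riemannian $2$-tori of a given area a flat one has the largest systole. We show that the corresponding statement for $3$-tori is false. Flat $3$-tori satisfy $\sys_1^3\leq\sqrt2\,\vol$, and we construct a smooth metric on $T^3$ with
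$$\sys_1^3>1.4175\,\vol.$$
It is built from two flat layers and two layers of the round projective space. As a consequence, Loewner's comparison of the length spectrum of a torus with that of a flat torus fails in every dimension $n\geq 3$, by a factor in the volume that grows exponentially with $n$.

We also show that the failure cannot be detected by perturbation. For $3\leq n\leq 9$ and $n=24$, the sharp inequality satisfied by flat $n$-tori holds for all Riemannian metrics that are $C^3$-close to the optimal flat one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The systolic inequality for tori.}

The {\it systole} $\sys_1(g)$ of a closed non-simply connected Riemannian manifold $(M^n,g)$ is the least length of a non-contractible closed curve. The {\it systolic ratio} is the scale invariant quantity $\SR(g)=\sys_1(g)^n/\vol(g)$. To maximize it over flat tori is the same as to find the densest lattice packing of balls in $\R^n$. The maximum is $\gamma_n^{n/2}$, where $\gamma_n$ is the Hermite constant. So every flat $n$-torus satisfies
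\begin{equation}\label{eq:loewner}
\sys_1(g)^n\leq\gamma_n^{n/2}\vol(g).
\end{equation}
Here $\gamma_2=2/\sqrt3$ is attained by the hexagonal lattice. By a theorem of Gauss, $\gamma_3^{3/2}=\sqrt2=1.41421\ldots$ is attained by the face-centered cubic lattice (see \cite{CS}).

Systolic geometry began in 1949, when C. Loewner proved that for $n=2$ the inequality (\ref{eq:loewner}) holds for {\it all} Riemannian metrics on the torus (see \cite{Pu}). Whether flat tori remain optimal for $n\geq3$ is a classical question; we refer to \cite{Be}, \cite{G2}, \cite{CK} for the history of the subject. To our knowledge it had not been decided for any $n\geq3$. Our main result is that the answer is negative.

\begin{theorem}\label{main}
There exists a smooth Riemannian metric $g$ on $T^3$ such that
$$\sys_1(g)^3>1.4175\,\vol(g).$$
In particular, the systolic ratio of $g$ is greater than that of every flat $3$-torus.
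\end{theorem}

The metric is explicit, up to an arbitrarily small smoothing. It has the form
$$\cos^2\psi(t)\,dx^2+\sin^2\psi(t)\,dy^2+dt^2,$$
so it is invariant under a free action of $T^2$. It can be chosen real analytic.

\begin{corollary}\label{flat3}
No flat metric on a closed $3$-manifold maximizes the systolic ratio among Riemannian metrics on this manifold.
\end{corollary}

\begin{proof}
C. El Mir and J. Lafontaine proved this for the non-orientable flat $3$-manifolds in \cite{EL1}, and for the orientable ones other than the torus in \cite{EL2}. Theorem \ref{main} is the remaining case.
\end{proof}

M. Gromov \cite{G1} proved that $\SR(g)\leq C(n)$ for all essential $n$-manifolds, including tori. Later work has simplified and extended this theorem and reduced the constant (\cite{Gu}, \cite{LLNR}, \cite{P}, \cite{N}). For tori K. Nakamura \cite{Nk} obtained $\SR(g)\leq n!$. The starting point of the present paper was the discussion of optimal constants by Y. Liokumovich, B. Lishak, A. Nabutovsky and R. Rotman in \cite[Section 1.1]{LLNR}, which is guided by the expectation that the extremal objects in such inequalities are the standard ones. The optimal constant in Gromov's inequality is known only for three manifolds: the $2$-torus, the projective plane \cite{Pu} and the Klein bottle \cite{Ba} (see \cite{IMV} for a recent account). On the first two the extremal metric has constant curvature. On the Klein bottle C. Bavard found that it consists of two M\"obius bands cut out of the round $\R P^2$. Our construction borrows from his the idea of using a band of a round projective space.

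There were good reasons to expect that tori behave differently from the Klein bottle. Loewner's averaging argument proves (\ref{eq:loewner}) in all dimensions for metrics conformal to a flat one. Moreover, Gromov deduced from the work of D. Burago and S. Ivanov \cite{BI} that (\ref{eq:loewner}) holds for every metric on $T^n$, if the systole is replaced by the {\it stable} systole (see \cite{IK}). If $\ell_g(\alpha)$ denotes the least length of a closed curve in the class $\alpha\in\pi_1(T^n)=\Z^n$, the stable systole is $\min_{\alpha\neq0}\lim_{N\to\infty}\ell_g(N\alpha)/N$. For $n=2$ it equals the systole. Theorem \ref{main} shows that for $n=3$ the stabilization cannot be omitted.

\medskip\noindent
{\bf Remarks and questions.}
1. We do not know the supremum of $\SR$ on $T^3$. By Theorem \ref{main} and \cite{Nk} it lies between $1.4175$ and $6$.
\par\noindent
2. We do not decide whether (\ref{eq:loewner}) holds for all metrics on $T^n$ for any $n\geq4$. Products do not help here, as $\gamma_n$ grows with $n$. The next two subsections contain what we can prove in higher dimensions. The cases $n=8$ and $n=24$ seem especially interesting.

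\subsection{Comparison with flat tori in all dimensions.}

Let us say that a flat metric $g_0$ on $T^n$ {\it dominates} $g$, if $\ell_{g_0}(\alpha)\geq\ell_g(\alpha)$ for all $\alpha\in\Z^n$. Loewner's proof shows that each metric on $T^2$ is dominated by a flat metric of the same area. This form of his theorem does not involve the Hermite constant, and it is false in every dimension above two.

\begin{theorem}\label{alldim}
For each $n\geq3$ there exists a smooth Riemannian metric $g$ on $T^n$ such that every flat metric $g_0$ dominating $g$ satisfies
$$\vol(g_0)>1.002^{\lfloor n/3\rfloor}\vol(g).$$
\end{theorem}

\subsection{Sharp local inequalities.}

The metric in Theorem \ref{main} is not a small perturbation of the face-centered cubic torus, and the next theorem shows that it cannot be. By a {\it root system} we will mean a rescaled copy of a root system all of whose components have type $A$, $D$ or $E$.

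\begin{theorem}\label{local}
Let $L\subset\R^n$, $n\geq 2$, be either a lattice whose shortest non-zero vectors include an irreducible root system of rank $n$, or the Leech lattice. Let $g_0$ be the flat metric on $\R^n/L$. Then every smooth metric $g$ that is sufficiently $C^3$-close to $g_0$ satisfies $\SR(g)\leq\SR(g_0)$. Equality holds only if $g$ is isometric to a constant multiple of $g_0$.
\end{theorem}

\noindent
{\bf Examples.} The densest lattices in dimensions $3,\dots,8$ are $A_3$, $D_4$, $D_5$, $E_6$, $E_7$, $E_8$ (see \cite{CS}). In dimension $9$ the densest lattice is $\Lambda_9$ (\cite{DW}), and its shortest vectors include $D_9$. In dimension $24$ it is the Leech lattice (\cite{CKu}). So in all these dimensions (\ref{eq:loewner}) holds in a neighbourhood of the optimal flat metric. In particular, on $T^3$ the systolic ratio has a local maximum which is strict, up to isometry and rescaling, but is not global.

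\subsection{Layered metrics: basic properties and some examples.}\label{layered}

Let $H>0$, and let $\psi:\R\longrightarrow(0,\frac\pi2)$ be a continuous $H$-periodic function. The continuous Riemannian metric
$$g_\psi=\cos^2\psi(t)\,dx^2+\sin^2\psi(t)\,dy^2+dt^2$$
on $\R^3$ is invariant under translations by the lattice
$$\Gamma=\{(i,j,kH):\ i,j,k\in\Z,\ \ i+j+k\text{ is even}\}.$$
We call the resulting metric on $T^3=\R^3/\Gamma$ a {\it layered metric}.

\begin{enumerate}
\item The level sets of $t$ are flat $2$-tori. Their lattice is generated by $(1,1,0)$ and $(1,-1,0)$. These two vectors have length $1$ and form the angle $2\psi(t)$. So the level torus is square when $\psi=\frac\pi4$, and hexagonal when $\psi=\frac\pi6$ or $\psi=\frac\pi3$. Its area is $\sin2\psi(t)$, and
\begin{equation}\label{eq:volume}
\vol(g_\psi)=\int_0^H\sin2\psi(t)\,dt.
\end{equation}

\item If $\psi\equiv\frac\pi4$ and $H=\frac1{\sqrt2}$, we get the face-centered cubic torus. It has systole $1$ and volume $\frac1{\sqrt2}=0.70710\ldots$.

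\item Suppose that $\psi$ takes both values $\frac\pi6$ and $\frac\pi3$. The vector $(\frac34,\frac14,0)$ has length $\frac{\sqrt3}4$ where $\psi=\frac\pi3$, and $(\frac14,\frac34,0)$ has the same length where $\psi=\frac\pi6$. If two such levels are at distance $d$, then the class $N(1,1,0)$ contains a closed curve of length $\frac{\sqrt3}2N+2d$. Hence the stable systole is at most $\frac{\sqrt3}2$. Taking $N=1$, we also see that the systole drops below $1$ when $\psi$ changes too quickly.
\end{enumerate}

\subsection{Plan of the paper.}

We start from example (2) and replace the square level tori by hexagonal ones, which have the same systole and smaller area. The price is that $H$ has to grow, as otherwise the classes $(\pm1,0,H)$ and $(0,\pm1,H)$ become too short. If one uses both kinds of hexagonal layers, then each of the directions $x$ and $y$ is expensive in one of them, and the loss in height turns out to be smaller than the gain in area.

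The difficulty is the passage from one kind of layer to the other. By example (3) it cannot be abrupt. It cannot be slow either, as the intermediate layers would then use up the gain. The right speed is $|\psi'|=\pi$. At this speed the transition layer is isometric to a neighbourhood of the Clifford torus in the round $\R P^3$ with systole $1$, and the classes $(1,\pm1,0)$ are non-trivial in $\pi_1(\R P^3)$. This gives a lower bound for their lengths that does not grow when the classes are multiplied. By the stable inequality, any counterexample has to rely on a bound of this kind.

Section 2 contains the length inequalities for layered metrics. In section 3 we choose $\psi$ and prove Theorems \ref{main} and \ref{alldim}. Section 4 is independent of these two sections and contains the proof of Theorem \ref{local}. There we average over families of closed curves, as Loewner did, but we first bend the curves in a way adapted to the metric. The resulting second variation is positive provided that no hyperplane contains too many shortest vectors of the lattice.

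\section{Length inequalities for layered metrics}

In this section we assume that $\psi$ is $H$-periodic, and that for all $s,t$
\begin{equation}\label{eq:psi}
\frac\pi6\leq\psi(t)\leq\frac\pi3,\qquad|\psi(t)-\psi(s)|\leq\pi|t-s|,\qquad\psi\Big(t+\frac H2\Big)=\frac\pi2-\psi(t).
\end{equation}
Let $\sigma$ be a piecewise smooth path in $\R^3$ from a point $p$ to $p+(i,j,kH)$, where $i,j,k$ are integers. Denote its length with respect to $g_\psi$ by $|\sigma|$.

\begin{lemma}[Projection inequality]\label{projection}
$|\sigma|\geq\max\{\frac{|i|}2,\frac{|j|}2,|k|H\}$.
\end{lemma}

\begin{proof}
Both $\cos\psi$ and $\sin\psi$ are at least $\frac12$, so $g_\psi\geq\frac14dx^2+\frac14dy^2+dt^2$.
\end{proof}

\begin{lemma}[Antipodal inequality]\label{antipodal}
If $i$ and $j$ are odd, then $|\sigma|\geq1$.
\end{lemma}

\begin{proof}
Define a map of $\R^3$ to the round $3$-sphere of radius $\frac1\pi$ in $\R^4$ by
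$$\Phi(x,y,t)=\frac1\pi\big(\cos\psi\cos\pi x,\ \cos\psi\sin\pi x,\ \sin\psi\cos\pi y,\ \sin\psi\sin\pi y\big),\qquad\psi=\psi(t).$$
The path $\Phi\circ\sigma$ is Lipschitz. Almost everywhere the square of its speed equals
$$\cos^2\psi\;\dot x^2+\sin^2\psi\;\dot y^2+\pi^{-2}\dot\psi^2,$$
where dots denote derivatives along $\sigma$. As $|\dot\psi|\leq\pi|\dot t|$, the length of $\Phi\circ\sigma$ is at most $|\sigma|$. Since $i,j$ are odd and $\psi$ is $H$-periodic, the endpoints of $\Phi\circ\sigma$ are antipodal. Their distance in the sphere is $1$.
\end{proof}

The next lemma is the usual calibration associated with Clairaut's integral.

\begin{lemma}[Clairaut inequality]\label{clairaut}
Let $0\leq a\leq\frac12$. If $|k|=1$ and $(i,j)\neq(0,0)$, then
$$|\sigma|\geq a+\int_0^H\sqrt{1-\frac{a^2}{\sin^2\psi(t)}}\,dt.$$
\end{lemma}

\begin{proof}
Reversing $\sigma$ if necessary, we can assume that $k=1$. Suppose that $j\neq0$, and consider the $C^1$ function
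$$f(x,y,t)=a\,\frac j{|j|}\,y+\int_0^t\sqrt{1-\frac{a^2}{\sin^2\psi(s)}}\,ds.$$
With respect to $g_\psi$ we have $|df|^2=\frac{a^2}{\sin^2\psi}+\big(1-\frac{a^2}{\sin^2\psi}\big)=1$. So $|\sigma|$ is at least the increment of $f$ along $\sigma$. This increment is $a|j|\geq a$ plus the integral over one full period.

If $j=0$, then $i\neq0$, and we argue in the same way with $x$ and $\cos\psi$ in place of $y$ and $\sin\psi$. By the last condition in (\ref{eq:psi}) this does not change the integral over a period.
\end{proof}

\begin{proposition}\label{criterion}
Assume that $\psi$ satisfies (\ref{eq:psi}), that $H\geq\frac12$, and that for some $a\in[0,\frac12]$
\begin{equation}\label{eq:criterion}
a+\int_0^H\sqrt{1-\frac{a^2}{\sin^2\psi(t)}}\,dt\geq1.
\end{equation}
Then $\sys_1(g_\psi)\geq1$.
\end{proposition}

\begin{proof}
A non-contractible closed curve in $\R^3/\Gamma$ lifts to a path $\sigma$ as above, where $(i,j,k)\neq(0,0,0)$ and $i+j+k$ is even.

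If $|k|\geq2$, then $|\sigma|\geq2H\geq1$ by Lemma \ref{projection}. If $|k|=1$, then $i+j$ is odd, so $(i,j)\neq(0,0)$, and Lemma \ref{clairaut} applies. If $k=0$, then $i$ and $j$ have the same parity. When both are odd, Lemma \ref{antipodal} applies. When both are even, one of them has absolute value at least $2$, and Lemma \ref{projection} applies.
\end{proof}

\section{Tori that are better than flat tori}

\subsection{Proof of Theorem \ref{main}.}

Put $b=0.2235$ and $H=2b+\frac13$. Let $\psi$ be the continuous $H$-periodic function that on four consecutive intervals of lengths $b,\frac16,b,\frac16$, respectively,
\begin{itemize}
\item equals $\frac\pi6$;
\item increases with slope $\pi$ from $\frac\pi6$ to $\frac\pi3$;
\item equals $\frac\pi3$;
\item decreases with slope $-\pi$ from $\frac\pi3$ to $\frac\pi6$.
\end{itemize}
It satisfies (\ref{eq:psi}), and $H>\frac12$. By (\ref{eq:volume}),
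\begin{equation}\label{eq:ourvolume}
\vol(g_\psi)=2b\cdot\frac{\sqrt3}2+\frac2\pi\int_{\pi/6}^{\pi/3}\sin2\theta\,d\theta=\sqrt3\,b+\frac1\pi<0.38712+0.31831=0.70543.
\end{equation}

We verify (\ref{eq:criterion}) for $a=\frac38$. Its left hand side equals
\begin{equation}\label{eq:ourlength}
\frac38+b\,\frac{\sqrt7+\sqrt{13}}4+\frac2\pi J,\qquad\text{where}\quad J=\int_{\pi/6}^{\pi/3}\sqrt{1-\frac{a^2}{\sin^2\theta}}\,d\theta.
\end{equation}
To compute $J$, put $r(\theta)=\sqrt{\sin^2\theta-a^2}/\cos\theta$. Then
$$1+r^2=\frac{1-a^2}{\cos^2\theta},\qquad a^2+r^2=(1-a^2)\tan^2\theta,\qquad rr'=\frac{(1-a^2)\sin\theta}{\cos^3\theta},$$
and therefore
$$\frac d{d\theta}\Big(\arctan r-a\arctan\frac ra\Big)=r'\Big(\frac1{1+r^2}-\frac{a^2}{a^2+r^2}\Big)=\frac{\sqrt{\sin^2\theta-a^2}}{\sin\theta}.$$
As $r(\frac\pi3)=\frac{\sqrt{39}}4$ and $r(\frac\pi6)=\frac{\sqrt{21}}{12}$, we obtain
\begin{align*}
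J&=\arctan\frac{\sqrt{39}}4-\arctan\frac{\sqrt{21}}{12}-\frac38\Big(\arctan\frac{2\sqrt{39}}3-\arctan\frac{2\sqrt{21}}9\Big)\\
&>1.0011-0.3648-\frac38\,(1.3351-0.7944)>0.4335.
\end{align*}
Also, $\frac{\sqrt7+\sqrt{13}}4>1.5628$. Hence (\ref{eq:ourlength}) is greater than
$$0.375+0.3492+0.2759=1.0001.$$
Proposition \ref{criterion} gives $\sys_1(g_\psi)\geq1$. Together with (\ref{eq:ourvolume}) this yields
$$\SR(g_\psi)>\frac1{0.70543}>1.4175.$$

It remains to smooth the metric. If $\lambda^{-2}g_\psi\leq g\leq\lambda^2g_\psi$, then $\SR(g)\geq\lambda^{-6}\SR(g_\psi)$. So the strict inequality persists when $\psi$ is replaced by an $H$-periodic trigonometric polynomial that is sufficiently close to it in the uniform norm. The resulting metric is real analytic. \qed

\medskip\noindent
{\bf Remark.} One can see that (\ref{eq:loewner}) fails without evaluating arctangents. The integrand in $J$ is concave. Its values at the five points $\frac\pi6+\frac{j\pi}{24}$, $j=0,\dots,4$, exceed $0.6614$, $0.7877$, $0.8477$, $0.8812$, $0.9013$. So the trapezoid rule gives $J>0.4316$. This suffices for (\ref{eq:criterion}) when $b=0.2242$, and then the volume is less than $0.7067<\frac1{\sqrt2}$.

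\subsection{Proof of Theorem \ref{alldim}.}

A flat metric on $T^n$ determines a positive definite quadratic form $q$ on $\R^n=\pi_1(T^n)\otimes\R$. The class $\alpha$ has length $\sqrt{q(\alpha)}$, and the volume is $\sqrt{\det q}$. Let $F(g)$ denote the infimum of $\sqrt{\det q}$ over all $q$ that dominate $g$. It is finite, as a large multiple of any $q$ dominates $g$.

\begin{lemma}\label{product}
Let $g_1$ and $g_2$ be Riemannian metrics on $T^{n_1}$ and $T^{n_2}$. Then
$$\liminf_{\epsilon\to0}\frac{F(g_1\oplus\epsilon^2g_2)}{\vol(g_1\oplus\epsilon^2g_2)}\geq\frac{F(g_1)}{\vol(g_1)}\cdot\frac{F(g_2)}{\vol(g_2)}.$$
\end{lemma}

\begin{proof}
Let $\epsilon\to0$ along a sequence, and let $q^\epsilon$ be forms dominating $g_1\oplus\epsilon^2g_2$ such that $\epsilon^{-n_2}\sqrt{\det q^\epsilon}$ has a finite limit. We need to show that this limit is at least $F(g_1)F(g_2)$. Completing the square, write
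$$q^\epsilon(\alpha,\beta)=q_1^\epsilon(\alpha)+\epsilon^2q_2^\epsilon(\beta-S^\epsilon\alpha),$$
where $S^\epsilon$ is a linear map. Then $\epsilon^{-2n_2}\det q^\epsilon=\det q_1^\epsilon\det q_2^\epsilon$. For all integer vectors $\alpha,\beta$ we have $q^\epsilon(\alpha,\beta)\geq\ell_{g_1}(\alpha)^2+\epsilon^2\ell_{g_2}(\beta)^2$. Taking $\alpha=0$, we see that $q_2^\epsilon$ dominates $g_2$. Taking $\beta$ so that $\beta-S^\epsilon\alpha\in[0,1]^{n_2}$, we see that
\begin{equation}\label{eq:almost}
q_1^\epsilon(\alpha)+\epsilon^2\max_{[0,1]^{n_2}}q_2^\epsilon\geq\ell_{g_1}(\alpha)^2\qquad\text{for all }\alpha\in\Z^{n_1}.
\end{equation}

There exists $c>0$ such that $\ell_{g_i}(\alpha)\geq c|\alpha|$ for $i=1,2$ and all $\alpha$. So all eigenvalues of $q_2^\epsilon$ are at least $c^2$. The same is true for $q_1^\epsilon$, as one sees by applying (\ref{eq:almost}) to $N\alpha$ and letting $N\to\infty$. Since the product of the two determinants is bounded, both sequences of forms are bounded. Pass to convergent subsequences. The limit of $q_2^\epsilon$ dominates $g_2$, and by (\ref{eq:almost}) the limit of $q_1^\epsilon$ dominates $g_1$. The lemma follows.
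\end{proof}

Let $g$ be the metric from Theorem \ref{main}. A flat metric that dominates $g$ has systole at least $\sys_1(g)$. By the theorem of Gauss,
$$F(g)\geq\frac{\sys_1(g)^3}{\sqrt2}>\frac{1.4175}{\sqrt2}\vol(g)>1.0023\,\vol(g).$$
For a circle, $F$ equals the length. Theorem \ref{alldim} now follows by applying Lemma \ref{product} repeatedly to $\lfloor n/3\rfloor$ copies of $(T^3,g)$ and at most two circles. \qed

\section{The proof of the local inequalities}

We identify symmetric matrices with bilinear forms, and write $|A|^2=\tr A^2$.

\begin{definition}\label{balanced}
A finite set $V$ of unit vectors in $\R^n$ with weights $c_v>0$, $v\in V$, is {\it balanced}, if the following conditions hold.
\begin{itemize}
\item[(a)] $\sum_vc_v\,vv^T=I$.
\item[(b)] If $A$ is symmetric and $A(v,v)=0$ for all $v\in V$, then $A=0$.
\item[(c)] If $\nu$ is a unit vector, $A$ is symmetric, $A\nu=0$, and $A(v,v)=0$ for all $v\in V\cap\nu^\perp$, then
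$$\sum_{v\in V\cap\nu^\perp}c_v|Av|^2\leq\frac12|A|^2.$$
\end{itemize}
\end{definition}

Conditions (a) and (b) are the eutaxy and perfection from Voronoi's characterization of locally densest lattices (see \cite{M}). Condition (c) will take care of the non-flat variations.

\subsection{Root systems and the Leech lattice.}

\begin{lemma}\label{examples}
An irreducible root system of rank $n$ in $\R^n$, and the set of shortest vectors of the Leech lattice, are balanced when rescaled to unit length and given the equal weights $c_v=n/|V|$.
\end{lemma}

\begin{proof}
Let $V$ be an irreducible root system. Condition (a) holds because the Weyl group acts irreducibly. The sum of the simple roots along any path in the Dynkin diagram is a root. So, if $A(v,v)=0$ for all roots, then induction on the distance in the diagram shows that $A(\alpha,\beta)=0$ for all simple roots $\alpha,\beta$. This proves (b).

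Let $N=|V|/n$ be the Coxeter number, so that $c_v=1/N$. It equals $n+1$ for $A_n$, $2n-2$ for $D_n$, and $12,18,30$ for $E_6,E_7,E_8$. To prove (c) we can assume that $\nu$ lies in the closed fundamental chamber. Then $V\cap\nu^\perp$ is the root system of a proper subdiagram. Let $V_1,V_2,\dots$ be its irreducible components, $r_i$ their ranks, $N_i$ their Coxeter numbers, and $P_i$ the orthogonal projections onto their spans. Put $P_0=I-\sum_{i\geq1}P_i$ and $N_0=0$.

We claim that $N_i+N_j\leq N$ for $i\neq j$. If one of the indices is $0$, this is clear from the list of Coxeter numbers. Otherwise $r_i+r_j\leq n-1$. At most one component contains the branch vertex of the diagram, so we can assume that $V_j$ has type $A$. If $V_i$ has type $A$, then $N_i+N_j\leq n+1\leq N$. If $V_i$ has type $D$ and $r_i\geq4$, then $V$ has type $D$ or $E$, and $N_i+N_j=2r_i+r_j-1\leq2n-4\leq N$. The only remaining case is $E_6+A_1\subset E_8$, where $14\leq30$.

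Applying (a) to each $V_i$, we get
$$\sum_{v\in V\cap\nu^\perp}c_v|Av|^2=\sum_i\frac{N_i}N\tr(AP_iA)=\sum_{i,j}\frac{N_i+N_j}{2N}\tr(P_jAP_iA).$$
The traces in the last sum are non-negative and add up to $|A|^2$. By (b) for $V_i$ we have $P_iAP_i=0$ for $i\geq1$, so the terms with $i=j$ vanish. Now (c) follows from the claim.

The shortest vectors of the Leech lattice form a spherical $11$-design (\cite{DGS}). This means that each polynomial of degree at most $11$ has the same average over $V$ as over the unit sphere. Conditions (a) and (b) follow at once; for (b) consider the polynomial $A(v,v)^2$. Let $u$ be a unit vector orthogonal to $\nu$. The formula for the moments of the sphere gives
$$\sum_vc_v\langle u,v\rangle^2\langle\nu,v\rangle^{2j}=\frac{1\cdot3\cdots(2j-1)}{26\cdot28\cdots(24+2j)},\qquad j=0,\dots,4,$$
where the right hand side is $1$ for $j=0$. Put $p(z)=(1-4z^2)(1-16z^2)$, so that $p(z)^2=1-40z^2+528z^4-2560z^6+4096z^8$. Then
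\begin{align*}
\sum_{v\in V\cap\nu^\perp}c_v\langle u,v\rangle^2&\leq\sum_vc_v\langle u,v\rangle^2p(\langle\nu,v\rangle)^2\\
&=1-\frac{40}{26}+\frac{3\cdot528}{728}-\frac{2560}{1456}+\frac{4096}{6656}=\frac{45}{91}<\frac12.
\end{align*}
Applying this to an orthonormal basis of $\nu^\perp$ made of eigenvectors of $A$, we obtain (c).
\end{proof}

\subsection{The second variation.}

Let $V$ be balanced. For a unit vector $\nu$, a symmetric matrix $B$ and $\epsilon>0$ put
$$z_v=\langle\nu,v\rangle,\qquad Y_v(\nu,B)=B(v,v)\nu-2z_vBv,\qquad D(\nu,B)=B\nu-\tfrac12(\tr B)\nu,$$
$$Q_\epsilon(\nu,B)=\frac14(\tr B)^2-\frac12|B|^2+\sum_vc_v\frac{|Y_v(\nu,B)|^2}{4(z_v^2+\epsilon)}.$$
Below, $B$ will be a Fourier coefficient of the metric and $\nu$ the direction of its frequency. The first two terms of $Q_\epsilon$ will come from the volume, and the last one from bending closed geodesics.

\begin{lemma}\label{positive}
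There exist $\epsilon,\kappa>0$ such that for all $\nu$ and $B$
$$Q_\epsilon(\nu,B)+\epsilon^{-1}|D(\nu,B)|^2\geq\kappa|B|^2.$$
\end{lemma}

\begin{proof}
The left hand side is continuous on the compact set $|\nu|=|B|=1$, and it does not decrease as $\epsilon$ decreases. So it is enough to show that at each point of this set its limit as $\epsilon\to0$ is positive or $+\infty$.

Write $B=A+\nu u^T+u\nu^T$, where $u\in\R^n$, $A$ is symmetric and $A\nu=0$. Then
$$Y_v=A(v,v)\nu-2z_vAv-2z_v^2u.$$
The limit is $+\infty$ unless $D(\nu,B)=0$ and $A(v,v)=0$ for all $v\in V\cap\nu^\perp$. So assume that these conditions hold. Then $Y_v=0$ when $z_v=0$. When $z_v\neq0$ we have
$$\frac{|Y_v|^2}{4z_v^2}=|Av|^2+\frac{A(v,v)^2}{4z_v^2}+\Big[z_v^2|u|^2+2z_v\langle Av,u\rangle-A(v,v)\langle u,\nu\rangle\Big].$$
The expression in brackets vanishes when $z_v=0$, so we may sum it over all of $V$. By (a), its weighted sum is $|u|^2-\langle u,\nu\rangle\tr A$. On the other hand,
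$$\frac14(\tr B)^2-\frac12|B|^2=\frac14(\tr A)^2-\frac12|A|^2+\langle u,\nu\rangle\tr A-|u|^2.$$
Thus the terms with $u$ cancel. As $\sum_vc_v|Av|^2=|A|^2$, the limit equals
$$\frac14(\tr A)^2+\Big(\frac12|A|^2-\sum_{z_v=0}c_v|Av|^2\Big)+\sum_{z_v\neq0}c_v\frac{A(v,v)^2}{4z_v^2}.$$
By (c) all three terms are non-negative. If the last one vanishes, then $A(v,v)=0$ for all $v\in V$, so $A=0$ by (b). But then $u=D(\nu,B)=0$, and $B=0$, a contradiction.
\end{proof}

We extend $Q_\epsilon(\nu,\cdot)$ to complex symmetric matrices as the sum of its values on the real and the imaginary part. Lemma \ref{positive} remains true, with Hermitian norms.

\subsection{Proof of Theorem \ref{local}.}

Rescale $L$ so that $\sys_1(g_0)=1$. By Lemma \ref{examples}, $L$ contains a balanced set $V$ of unit vectors. Fix $\epsilon$ and $\kappa$ as in Lemma \ref{positive}. Integrals and the $L^2$-norm $\|\cdot\|$ are taken with respect to the invariant probability measure on $\R^n/L$. The letters $c,C$ denote positive constants depending only on $L$.

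\medskip\noindent
{\it Harmonic coordinates.} Solve the equations $\Delta_g(x_j+u_j)=0$, $j=1,\dots,n$, for $L$-periodic functions $u_j$ with zero mean. By Schauder estimates, $u=(u_1,\dots,u_n)$ is small in $C^3$ when $g$ is $C^3$-close to $g_0$. So $x\mapsto x+u(x)$ is a diffeomorphism of the torus, and it takes $g$ to a smooth metric that is $C^2$-close to $g_0$. Replacing $g$ by a constant multiple of this metric, we can assume that
\begin{equation}\label{eq:harmonic}
\sum_i\partial_i\big(\sqrt{\det g}\,g^{ij}\big)=0\qquad\text{for all }j,
\end{equation}
and that $g=I+m+h$, where $m$ is constant, $\tr m=0$, $\int h=0$, and $|m|+\|h\|_{C^2}\leq\delta$. Here $\delta>0$ can be taken as small as we wish.

Write $h=\sum_kh_ke^{2\pi i\langle k,x\rangle}$, where $k$ runs over the non-zero vectors of the dual lattice, and put $\nu_k=k/|k|$. For $|X|\leq\delta$ we have
$$\sqrt{\det(I+X)}\,(I+X)^{-1}=I+\tfrac12(\tr X)I-X+R(X),$$
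where $R$ is $C\delta$-Lipschitz. By (\ref{eq:harmonic}), $D(\nu_k,h_k)=R_k\nu_k$, where $R_k$ is the $k$th Fourier coefficient of $R(m+h)-R(m)$. Hence $\sum_k|D(\nu_k,h_k)|^2\leq C\delta^2\|h\|^2$. For small $\delta$, Lemma \ref{positive} now gives
\begin{equation}\label{eq:coercive}
\sum_kQ_\epsilon(\nu_k,h_k)\geq\frac\kappa2\|h\|^2.
\end{equation}

\noindent
{\it The volume.} We have $\sqrt{\det(I+X)}=1+\frac12\tr X+\frac18(\tr X)^2-\frac14|X|^2+O(|X|^3)$. Integrating this for $X=m+h$, we obtain
\begin{equation}\label{eq:volexp}
2\log\frac{\vol(g)}{\vol(g_0)}\geq\frac14\|\tr h\|^2-\frac12\|h\|^2-C|m|^2-C\delta\|h\|^2.
\end{equation}

\noindent
{\it The systole.} Fix $v\in V$, and let $\xi$ be a smooth $L$-periodic vector field. For each $x$ the curve $s\mapsto x+sv+\xi(x+sv)$, $s\in[0,1]$, is closed and non-contractible in $\R^n/L$. So its energy is at least $\sys_1(g)^2$. Averaging over $x$, we get
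$$\sys_1(g)^2\leq\int g_{x+\xi(x)}(v+\partial_v\xi,\,v+\partial_v\xi)\,dx.$$
Expand $h(x+\xi(x))$ by Taylor's formula, and integrate the term $\partial_\xi h(v,v)$ by parts. As $h$ and $\partial_v\xi$ have zero mean, the right hand side is at most
\begin{equation}\label{eq:energy}
1+m(v,v)+\int\Big(2h(v,\partial_v\xi)-h(v,v)\dv\xi+|\partial_v\xi|^2\Big)+C\delta\big(\|\xi\|^2+\|\partial_v\xi\|^2\big).
\end{equation}
This does not require $\xi$ to be small, since the bound on the derivatives of $h$ is global. Now choose
$$\xi=\sum_k\frac{\zeta_k}{2\pi i|k|}e^{2\pi i\langle k,x\rangle},\qquad\zeta_k=\frac{Y_v(\nu_k,h_k)}{2(\langle\nu_k,v\rangle^2+\epsilon)}.$$
This field is real, because $\zeta_{-k}=-\overline{\zeta_k}$. As $|\zeta_k|\leq C|h_k|$, it is smooth, and $\|\xi\|+\|\partial_v\xi\|\leq C\|h\|$. The Fourier coefficients of $\partial_v\xi$ and $\dv\xi$ are $\langle\nu_k,v\rangle\zeta_k$ and $\nu_k^T\zeta_k$. By Parseval's identity the integral in (\ref{eq:energy}) equals
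$$\sum_k\Big(-\mathrm{Re}\,\big\langle Y_v(\nu_k,h_k),\zeta_k\big\rangle+\langle\nu_k,v\rangle^2|\zeta_k|^2\Big)\leq-G_v,\qquad G_v=\sum_k\frac{|Y_v(\nu_k,h_k)|^2}{4(\langle\nu_k,v\rangle^2+\epsilon)}.$$
Note that $0\leq G_v\leq C\|h\|^2$. Since $\log s\leq s-1$, we conclude that for each $v\in V$
\begin{equation}\label{eq:onev}
2\log\sys_1(g)\leq m(v,v)-G_v+C\delta\|h\|^2.
\end{equation}

We use (\ref{eq:onev}) in two ways. By (a), $\sum_vc_v=n$ and $\sum_vc_vm(v,v)=\tr m=0$. Therefore
$$2n\log\sys_1(g)\leq-\sum_vc_vG_v+C\delta\|h\|^2.$$
Also, by (b) and the identity $\sum_vc_vm(v,v)=0$, there exists $v\in V$ with $m(v,v)\leq-c|m|$. Therefore
$$2n\log\sys_1(g)\leq-c|m|+C\delta\|h\|^2.$$
Add the last two inequalities with the weights $1-\sqrt\delta$ and $\sqrt\delta$, and subtract (\ref{eq:volexp}). This yields
$$2\log\frac{\SR(g)}{\SR(g_0)}\leq-\sum_kQ_\epsilon(\nu_k,h_k)+C\sqrt\delta\,\|h\|^2-c\sqrt\delta\,|m|+C|m|^2.$$
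Recall that $|m|\leq\delta$. By (\ref{eq:coercive}), for small $\delta$ the right hand side is at most
$$-\frac\kappa4\|h\|^2-\frac c2\sqrt\delta\,|m|.$$
So $\SR(g)\leq\SR(g_0)$, and equality implies that $h=0$ and $m=0$. This finishes the proof of Theorem \ref{local}. \qed

\end{document}
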